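\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,mathrsfs}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\G}{\mathbf G}
\newcommand{\D}{\mathbf D}
\newcommand{\one}{\mathbf 1}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\sL}{\mathscr L}
\newcommand{\sV}{\mathscr V}
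\newcommand{\sv}{\mathsf v}
\newcommand{\cc}{\mathsf c}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\hot}{\mathbin{\hat\otimes}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Diagonal classes at an arbitrary prime]{An Euler system of diagonal classes for $\GL_2\times\GL_2$ at an arbitrary prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a conjugate self-dual twist of the Rankin--Selberg convolution of two newforms by a Hecke character of an imaginary quadratic field. We construct a tame anticyclotomic Euler system for $V$, with no hypothesis on the two newforms at $p$, and prove an explicit reciprocity law for it. If the character has dominant weight and $V$ is irreducible, we deduce the Bloch--Kato conjecture in analytic rank zero for every prime $p$.
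\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Alonso, Castella and Rivero \cite{ACR} obtained an anticyclotomic Euler system for the product of two modular forms by deforming diagonal cycles in Hida families. In this paper we build such a system directly in each weight, and compute its dual exponential by $p$-adic Hodge theory. No families appear, and the two forms may have any type at $p$. This leads to cases of the Bloch--Kato conjecture which hold for every prime.

\subsection{Statement of the main results}

Fix an imaginary quadratic field $K$ and a Hecke character $\psi$ of $K$ of infinity type $(1-k,0)$, $k\ge2$, with theta series $\theta_\psi$. Fix newforms $g,h$ of weights $l\ge m\ge2$ such that the characters of $\theta_\psi,g,h$ have trivial product, and write $N$ for the product of the three levels. Let $p$ be any prime and $E$ a sufficiently large finite extension of $\Q_p$, with ring of integers $\cO$. As in \cite{ACR}, put
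\[
V=V_g\otimes V_h(\psi_{\mathfrak P}^{-1})(1-c),\qquad c=(k+l+m-2)/2,
\]
where $V_f$ is the dual of Deligne's representation of a newform $f$, and $V_{\theta_\psi}=\Ind_K^\Q\psi_{\mathfrak P}^{-1}$. Fix a $G_K$-stable lattice $T\subset V$. The weights are \emph{balanced} if $l-m<k<l+m$. Otherwise $k\ge l+m$ or $l\ge k+m$.

The Euler system of \cite[Thm.~A]{ACR} requires an odd prime $p\nmid N$. It also requires that $p$ split in $K$, that $p$ not divide the class number, and that $g$ and $h$ be ordinary; for $(k,l,m)=(2,l,l)$ its tame part is constructed without these three conditions. Alonso, B\"uy\"ukboduk, Cauchi and Lei \cite{ABCL} allow one of the two forms to be non-ordinary when $l=m=2$. Variants with two CM factors are due to Castella--Do \cite{CD} and, for inert $p$ and balanced weights, to Marannino \cite{Mar}. Our only hypothesis at $p$ is the following:
\begin{equation}\tag{P}\label{P}
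\text{if $l\ge k+m$, then $p$ splits in $K$.}
\end{equation}

Let $\cS$ be the set of squarefree products of primes $q\nmid pN$ split in $K$. Choose a prime $\mathfrak q$ above each such $q$, and put $P_{\mathfrak q}(X)=\det(1-\Fr_{\mathfrak q}^{-1}X\mid V^\vee(1))$. Let $K[n]$ be the full ring class field of conductor $n$.

\begin{mainthm}\label{thmA}
Assume \eqref{P}. There are classes $\kappa_n\in H^1(K[n],T)$, $n\in\cS$, such that
\[
\cor_{K[nq]/K[n]}(\kappa_{nq})=P_{\mathfrak q}(\Fr_{\mathfrak q}^{-1})\,\kappa_n
\]
whenever $nq\in\cS$ with $q$ prime. The class $\kappa=\cor_{K[1]/K}(\kappa_1)$ is a nonzero scalar times a diagonal class, for test vectors which can be prescribed as in \S\ref{sec:norm}.
\end{mainthm}

For unbalanced weights the diagonal classes are defined in \S\ref{sec:classes}. Our reciprocity law (Theorem~\ref{thm:ERL}) expresses their dual exponential as a Rankin--Cohen bracket, and has the following consequence. Here $\Sel$ is the Bloch--Kato Selmer group.

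\begin{mainthm}\label{thmB}
Assume \eqref{P}, that the weights are unbalanced, and that $L(V,0)\neq0$. Then the classes of Theorem~\ref{thmA} can be chosen so that:
\begin{enumerate}
\item[(i)] $\res_v\kappa\notin H^1_f(K_v,V)$ for exactly one place $v\mid p$; in particular $\kappa\notin\Sel(K,V)$;
\item[(ii)] if the places above $p$ split completely in a subextension $K'/K$ of $K[n]$, then
\[
\res_w\cor_{K[n]/K'}(\kappa_n)\in H^1_f(K_v,V)+E\cdot\res_v\kappa\qquad\text{for all }w\mid v\mid p.
\]
\end{enumerate}
\end{mainthm}

Kolyvagin's method then gives our main application.

\begin{mainthm}\label{thmC}
Suppose that $V$ is absolutely irreducible, or that neither $g$ nor $h$ has complex multiplication. If $k\ge l+m$, then for every prime $p$
\[
L(V,0)\neq0\quad\Longrightarrow\quad\Sel(K,V)=0.
\]
If $l\ge k+m$, the same holds for every prime $p$ split in $K$.
\end{mainthm}

\begin{remark}
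For $k\ge l+m$ this implication is \cite[Thm.~C]{ACR}. Besides the conditions on $p$ listed above, that theorem assumes that $g$ and $h$ are non-Eisenstein and $p$-distinguished, that $V$ has big image, that all finite local root numbers are $+1$, and that the gcd of the levels is squarefree. Theorem~\ref{thmC} replaces all of these by irreducibility. For instance, $p$ may be $2$ or ramified in $K$, and all three forms may be supercuspidal at $p$. The range $l\ge k+m$ is not covered by \cite[Thm.~C]{ACR}. We do not use the unpublished work \cite{JNS}.
\end{remark}

\begin{remark}
Unlike \cite{ACR}, we construct no norm-compatible classes along the anticyclotomic $\Z_p$-extension, and so we say nothing about the main conjecture. Theorem~\ref{thmC} also leaves open the balanced weights, and the non-split primes when $l\ge k+m$.
\end{remark}

\subsection{The method}

In unbalanced weights, the kernel used by Bertolini--Seveso--Venerucci \cite{BSV} to define diagonal classes has a pole along the diagonal of $\PP^1\times\PP^1$. We lift the two forms of smaller weight to coefficient modules on which this kernel can still be integrated. For finite slope these are modules of distributions. In the remaining cases they consist of differential forms on the Drinfeld or Lubin--Tate tower. Such lifts are suggested by the Breuil--Strauch conjecture and by the work of Dospinescu--Le Bras \cite{DLB} and Pan \cite{Pan}; we prove the weak form that we need.

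The reciprocity law is proved on a small disc, in the spirit of Kato's law and of Colmez's proof of it \cite{Col}. Burungale and Sangiovanni Vincentelli \cite{BS1,BS2} have recently constructed integral \'etale classes for theta series on modular curves at split primes, and proved a law of this kind for their products with Eisenstein classes. In \S\ref{sec:theta} we obtain bounded theta classes on all Shimura curves and at all primes by a different argument. The norm relations use the zeta integral method of \cite{LSZ}. The descent adapts \cite{Rub} to split primes, as proposed in \cite{JNS}, using Frobenius elements close to the identity; compare \cite[\S3.2]{BS2}.

\part{The Euler system}

\section{Preliminaries}

We fix an isomorphism $\C\cong\C_p$. We enlarge $E$, or extend coefficients to $\C_p$, when convenient. The cyclotomic character is $\epsilon$ and complex conjugation is $\cc$.

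\subsection{Shimura curves}

Let $B$ be an indefinite quaternion algebra over $\Q$, possibly $M_2(\Q)$. Put $\G=B^\times$, $\G_p=\G(\Q_p)$ and $\G^p=\G(\A_f^p)$. A superscript $1$ denotes elements of reduced norm one. Fix an embedding $\G_p\subset\GL_2(E)$, with image $\GL_2(\Q_p)$ if $B$ splits at $p$. For a neat level $U=U^pU_p$ let $Y_U$ be the Shimura curve over $\Q$, let $X_U$ be its compactification, and put $\overline Y_U=Y_{U,\overline\Q}$.

We use the same letter for a representation of $U_p$ and its sheaf. The standard representation $\sV$ is a summand of the Tate module of the universal abelian surface, and $\det\sV=E(1)$. Put $\sL_r=\Sym^r\sV$. The associated connection $\sV_\dR$ contains the line bundle $\omega=\Fil^0$, and modular forms of weight $k$ are sections of $\omega^k$ on $X_U$.

The Hodge--Tate line $\omega^{-1}(1)\subset\sV\otimes\hat\cO$ defines a map $x$ from the tower to $\PP^1$, which is $\G_p$-equivariant and $\G^p$-invariant \cite{Sch15}. A point $x\in\A^1$ stands for the line spanned by $\sv=(x,1)$. We choose the basis of $E^2$ so that $x=\infty$ at some $\overline\Q_p$-point of the tower: an ordinary point if $B$ splits at $p$, and a CM point otherwise.

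The direct images of $\sL_r\otimes\hat\cO$ from the pro-(Kummer-)\'etale site are $\omega^{-r}(r)$ in degree $0$ and $\omega^{r+2}(-1)$ in degree $1$. This gives the Hodge--Tate sequence \cite{Fal,Sch13,DLLZ}
\begin{equation}\label{eq:HT}
0\to H^1(X_U,\omega^{-r})\otimes\C_p(r)\to H^1(\overline Y_U,\sL_r)\otimes_E\C_p\to H^0(X_U,\omega^{r+2})\otimes\C_p(-1)\to0.
\end{equation}
Put $\D(-)=(-\otimes_EB_\dR)^{G_E}$. The representation $H^1(\overline Y_U,\sL_r)$ is de Rham, the filtration on its $\D$ jumps at $-r$ and $1$, and \eqref{eq:HT} identifies $\Fil^1$ with the modular forms of weight $r+2$.

\subsection{Galois representations}

For a newform $f$ of weight $r+2$ which transfers to $B$, put
\[
M=V_f^\vee(r),\qquad\pi=\pi^p\otimes\pi_p=\varinjlim_U\Hom_{G_\Q}\bigl(M,H^1_c(\overline Y_U,\sL_r)\bigr).
\]
This is an irreducible representation of $\G(\A_f)$. A basis $\omega_M$ of $\Fil^1\D(M)$ identifies it with a space of cusp forms. When we speak of invariant trilinear forms or of temperedness, we twist $\pi$ by the power of $|\Nrd|$ that makes it unitary.

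For $?\in\{\emptyset,c\}$ let $\tilde H^i_?(U^p)=\bigl(\varprojlim_n\varinjlim_{U_p}H^i_?(\overline Y_U,\cO/p^n)\bigr)[1/p]$, and let $\tilde H^i_?$ be the union over $U^p$. The group $\G(\A_f)$ acts by isometries, and $\pi\otimes\sL_r^\vee\subset\Pi:=\Hom_{G_\Q}(M,\tilde H^1_c)$.

\begin{lemma}\label{lem:HS}
Let $F$ be a number field and $W$ a Banach representation of $U_p\times G_F$ with stable unit ball $W^\circ$. Let $z\in(\tilde H^1_?(U^p)\hot W)^{U_p\times G_F}$ be an eigenvector of $T_\ell^2-(\ell+1)^2S_\ell$, for a good prime $\ell$, with eigenvalue $a\ne0$. Then $z$ comes from a unique such eigenvector in $H^1_?(Y_{U,F},W)$. If $\|z\|\le1$, then $a^2$ times this class comes from $H^1_?(Y_{U,F},W^\circ)$.
\end{lemma}

\begin{proof}
In the Hochschild--Serre sequence of the tower, the obstruction to lifting $z$ and the ambiguity of a lift lie in the cohomology of $U_p\times G_F$ with values in $\tilde H^0_?\hot W^\circ$. The operator kills $\tilde H^0_?$. So $az$ has a lift, and we apply the operator to it.
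\end{proof}

For cuspidal $\pi$ we have $a\ne0$, and we use the lemma without comment to regard eigenvectors as classes on $Y_{U,F}$.

\subsection{Trilinear forms}

Let $(\pi_i,M_i,r_i)$, $i=1,2,3$, be attached to three newforms whose characters have trivial product, with $r_1$ largest. Write
\[
r_1=r_2+r_3+2s,\qquad\mathbf V=M_1^\vee\otimes M_2^\vee\otimes M_3^\vee(r_1-s-1).
\]
For the triple $\theta_\psi,g,h$ we have $\mathbf V=\Ind_K^\Q V$. By Carayol and Saito, $\mathbf V$ is pure of weight $-1$ at every prime. Hence $H^1(K_v,V)=0$ for $v\nmid p$, and $H^1_f(K_v,V)=\ker(\exp^*)$ for $v\mid p$.

The weights are unbalanced exactly when $s\ge1$. In that case the Rankin--Cohen bracket
\begin{equation}\label{eq:RC}
[G,H]=\sum_{i+j=s-1}(-1)^j\binom{r_3+s}{i}\binom{r_2+s}{j}G^{(i)}H^{(j)}
\end{equation}
maps $\pi_2\otimes\pi_3$ to the modular forms of weight $r_1+2$. These have an invariant pairing with $\pi_1$, unique up to a scalar, and we put $I(\phi_1\otimes\phi_2\otimes\phi_3)=\langle\phi_1,[\phi_2,\phi_3]\rangle$. This is the trilinear period.

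\begin{theorem}[Harris--Kudla \cite{HK}, Prasad \cite{Pra}]\label{thm:HK}
At each prime $\ell$ the invariant forms on $\pi_{1,\ell}\otimes\pi_{2,\ell}\otimes\pi_{3,\ell}$ span a space of dimension at most one, and a nonzero form does not vanish on the spherical vectors if the three factors are unramified. If $s\ge1$, then $L(\mathbf V,0)\ne0$ if and only if $I\ne0$ for some indefinite $B$ to which the three forms transfer.
\end{theorem}

In particular we may write $I=I^p\otimes I_p$.

\section{Diagonal classes in all weights}\label{sec:classes}

\subsection{Coefficient modules}

A \emph{coefficient module} is a union $W$ of a sequence of $E$-Banach spaces with compact inclusions, called its steps, with operators $x,\partial$ that are bounded on each step. We require that $x\partial-\partial x=1$, and that $\partial$ be injective on $W$ with finite-dimensional cokernel. An example is the space of distributions $\cO(D^\circ)^\vee$ on an open disc $D^\circ\subset\A^1$, with $(\partial\mu)(F)=\mu(F')$.

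Given $r\ge0$, we let $\mathfrak{gl}_2$ act on $W$ by
\[
\mat abcd\longmapsto\partial\circ\bigl(b+(a-d)x-cx^2\bigr)+r(cx+d).
\]
On each step this integrates to an analytic action of a small rigid subgroup of $\GL_2$. On distributions it is the usual action of weight $r$. Any $\gamma\in(W/\partial W)^\vee$ gives an equivariant map $W\to\sL_r$, $\mu\mapsto\gamma(\sv^r\mu)$.

\begin{definition}
A \emph{lift} of a finite-dimensional subspace $\mathcal N\subset\pi_p$ consists of a coefficient module $W$, a linear map $\mathcal N\to(W/\partial W)^\vee$, $v\mapsto\gamma_v$, and a $\G^p$-equivariant map $\pi^p\to(\Pi\hot W)^{U_p}$, $\phi\mapsto\tilde\phi$, with values in one step, such that
\[
\gamma_v(\sv^r\tilde\phi)=\phi\otimes v\quad\text{in }\Pi\otimes\sL_r\qquad(v\in\mathcal N).
\]
\end{definition}

\subsection{Existence of lifts}

Suppose first that $B$ splits at $p$ and $\pi_p$ is not supercuspidal. Then $\pi_p$ is a quotient of an induced representation $\mathcal I$, the locally constant sections of a line bundle on $\PP^1(\Q_p)$. Trivializing the bundle over $\Q_p$ by translations, we have
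\[
\mat{p^j}a01\one_{\Z_p}=\alpha^j\one_{a+p^j\Z_p}
\]
for a scalar $\alpha$. If $\pi_p$ is special then $\ord_p\alpha=r/2$. A principal series has two such models, whose valuations add up to $r+1$, and we choose one with $\ord_p\alpha\le(r+1)/2$.

\begin{lemma}\label{lem:AV}
Let $D=a+p^j\Z_p$, and let $D^\circ$ be an open rigid disc containing $D$. The line spanned by $\one_D$ has a lift with $W=\cO(D^\circ)^\vee$ and $\gamma_{\one_D}(\mu)=\mu(1)$.
\end{lemma}

\begin{proof}
A vector $\phi\in\pi^p$ gives a map $\mathcal I\otimes\sL_r^\vee\to\Pi$, hence a $\Pi$-valued functional on locally polynomial functions of degree $\le r$ on $D$. Since $\G_p$ acts by isometries, its value on $\one_{b+p^n\Z_p}(x-b)^i$ has norm $O(|p^i/\alpha|^n)$. As $\ord_p\alpha<r+1$, the theorem of Amice--V\'elu and Vishik extends it uniquely to a distribution of order $\ord_p\alpha$. Uniqueness gives the equivariance; compare \cite{Em}.
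\end{proof}

Now suppose that $B$ ramifies at $p$ or that $\pi_p$ is supercuspidal. Let $B'$ be the definite algebra obtained by changing the invariants of $B$ at $p$ and $\infty$, and put $J=B_p'^\times$. Let $\cM$ be the Lubin--Tate (equivalently, Drinfeld) space at infinite level over $\C_p$, with its action of $\G_p\times J$. We use the following facts.
\begin{enumerate}
\item[(M1)] The basic locus of the tower of tame level $U^p$ is $B'^\times\backslash(\cM\times\G^p/U^p)$. It is the whole tower if $B$ ramifies at $p$. On $\cM$ the connection $\sV_\dR$ is constant, with fibre a two-dimensional representation $\mathbb D$ of $J$. The map $x$ makes $\cM$ a $J$-torsor over $\PP^1$ if $B$ ramifies at $p$, and over $\PP^1\smallsetminus\PP^1(\Q_p)$ otherwise \cite{SW}.
\item[(M2)] The groups $\G_p^1$ and $J^1$ act trivially on $\pi_0(\cM)$ \cite{Str}.
\item[(M3)] Pullback identifies both $\varinjlim_{U_p\subset\G_p}H^1_{\dR,c}(\cM/U_p)$ and $\varinjlim_{U'\subset J}H^1_{\dR,c}(\cM/U')$ with the $\G_p\times J$-smooth vectors of $H^1_c(\cM,\hat\cO)$ \cite[\S4]{CDN}.
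\end{enumerate}
Each $\cZ=\cM/U'$ is a Stein curve, \'etale over $\PP^1$, with a $\G_p$-equivariant model over $E$. Put $\cZ^\circ=\cZ\smallsetminus x^{-1}(\infty)$. By Serre duality $H^1_c(\cZ,\cO)=\Omega^1(\cZ)^\vee$, and $H^1_{\dR,c}(\cZ)$ consists of the functionals that kill exact forms. The map $H^1_{\dR,c}(\cZ^\circ)\to H^1_{\dR,c}(\cZ)$ is onto. We also recall that exact forms are closed in $\Omega^1$ of a smooth Stein curve, and that smooth dagger affinoids have finite-dimensional de Rham cohomology \cite{GK}.

\begin{lemma}\label{lem:DS}
There are a curve $\cZ=\cM/U'$ and a $\G_p^1$-equivariant map $\pi_p\to H^1_{\dR,c}(\cZ)$, $v\mapsto\gamma_v$, with the following property. Let $\mathcal N\subset\pi_p$ be finite-dimensional, and lift the $\gamma_v$, $v\in\mathcal N$, linearly to $\cZ^\circ$. For every large member $Z$ of a suitable affinoid exhaustion of $\cZ^\circ$, these functionals belong to a lift of $\mathcal N$ whose module $W$ is a direct summand of $\Omega^1(Z^\dagger)$, with $\partial=-d/dx$.
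\end{lemma}

\begin{proof}
Let $\mathcal A'$ be the space of smooth functions $\varphi:J\times\G^p\to\Sym^r\mathbb D$ which are equivariant under $B'^\times$. It is a semisimple representation, whose $\pi^p$-part is the Jacquet--Langlands transfer $\pi^p\otimes\pi'_p$. Our hypothesis gives $\dim\pi'_p>1$.

The quotient map $\sV_\dR\to\omega^{-1}$ turns each value of $\varphi$ into a section of $\omega^{-r}=x^*\cO(-r)$ on $\cM$. Let $\iota_b$ be the uniformization map on the copy $\cM\times\{b\}$; it is a local isomorphism. For $\gamma\in H^1_c(\cM,x^*\cO(r))$ and $\varphi$ both fixed by $U'$, put
\[
\Lambda(\gamma\otimes\varphi)=\vol(U')\sum_{(j,b)\in B'^\times\backslash(J/U'\times\G^p/U^p)}\iota_{b*}\bigl(j\gamma\cdot\varphi(j,b)\bigr).
\]
By \cite[Thm.~IV.2.1]{Sch15} this finite sum is an element of $\tilde H^1_c(U^p)\hot\C_p$. The map $\Lambda$ is $J$-invariant and $\G(\A_f)$-equivariant. It is continuous on $H^1_c(\cZ,\cO(r))$, because integral classes supported in a fixed affinoid have bounded image.

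Let $\gamma\in H^1_{\dR,c}(\cZ)$, and consider the restriction of $\Lambda(-\otimes\varphi)$ to $\gamma\cdot H^0(\PP^1,\cO(r))=\gamma\otimes\sL_r^\vee$. By (M3), $\gamma$ also comes from some $\cM/U_p$. The same sum therefore defines a class in $H^1_\dR(X_U,\Sym^r\sV_\dR)$, and the restriction in question is its image in $H^1(X_U,\omega^{-r})$, embedded by \eqref{eq:HT}. As $\gamma$ and $\varphi$ vary, these de Rham classes span all pushforwards of compactly supported classes on the copies of $\cM/U_p$.

We claim that their span has nonzero $\pi$-part in $H^1(X_U,\omega^{-r})$. Suppose $B$ splits at $p$. The cokernel of the pushforward embeds in the de Rham cohomology of the overconvergent ordinary locus $x^{-1}(\PP^1(\Q_p))$. In the limit over $U_p$, this is admissible and induced from the Borel subgroup. The unipotent radical acts trivially on an admissible representation of the Borel subgroup, so there is no supercuspidal constituent, and the claim follows.

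Suppose $B$ ramifies at $p$. If the claim fails, then by Serre duality some nonzero form in $\pi^\vee$ is exact on every copy of $\cM/U_p$. Its de Rham class then comes from the group cohomology of the uniformizing groups with values in $H^0_\dR(\cM/U_p)\otimes\Sym^r\mathbb D$. By (M2) the form is fixed by $\G_p^1$. So it is a rigid analytic modular form on Drinfeld's half-plane with zero residues, and it vanishes by \cite{Tei}. This proves the claim.

Let $J_0\subset J$ be maximal compact. Choose $0\ne\varphi_p\in\pi'_p$ with zero average over $J_0^1$, and $U'$ normal in $J_0$ fixing $\varphi_p$. Since $\pi'_p$ is irreducible, the map
\[
\pi^p\otimes H^1_c(\cZ,\cO(r))\to\tilde H^1_c\hot\C_p,\qquad\phi\otimes\gamma\mapsto\Lambda(\gamma\otimes\phi\otimes\varphi_p),
\]
is nonzero on $\pi^p\otimes H^1_{\dR,c}(\cZ)\otimes\sL_r^\vee$. By the Eichler--Shimura relation and \cite{BLR}, it takes values in $\Pi\hot(M\otimes\C_p)$. Restrict it to the $E$-model and apply a suitable continuous functional $M\otimes\C_p\to E$. We obtain an equivariant map to $\Pi$ which induces a nonzero, hence surjective, map $H^1_{\dR,c}(\cZ)\to\pi_p$. As a smooth representation of $\G_p^1$, $\pi_p$ is projective, and we let $v\mapsto\gamma_v$ be an equivariant section.

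By duality, each $\phi$ gives an invariant element of $\Pi\hot H^0(\cZ,\Omega^1(-r))$ with zero average over $J_0^1$. Exhaust $\cZ^\circ$ by Weierstrass affinoids $Z$ whose geometric components are $J_0^1$-stable, as (M2) allows. Let $W\subset\Omega^1(Z^\dagger)$ consist of the forms with zero average. It contains no locally constant multiple of $dx$ other than $0$, so $\partial$ is injective. Restriction to $Z$ gives $\tilde\phi$.
\end{proof}

\subsection{Admissible tensors}

We write $x_i,\partial_i,\sv_i$ for the operators on the $i$-th factor.

\begin{definition}
A tensor $u\in\pi_{2,p}\otimes\pi_{3,p}$ is \emph{admissible} if it can be written as $\sum_av_a\otimes w_a$, where $\{v_a\}$ and $\{w_a\}$ are bases of subspaces with lifts $W_2$ and $W_3$, in such a way that $\sum\gamma_{v_a}\otimes\gamma_{w_a}$ extends to a functional
\[
\gamma:(W_2\otimes W_3)[(x_2-x_3)^{-1}]\to E
\]
which kills the images of $\partial_2$ and $\partial_3$ and is continuous on each $(x_2-x_3)^{-n}W_2\otimes W_3$.
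\end{definition}

\begin{proposition}\label{prop:adm}
Suppose that $I_p\neq0$ and $\dim\pi_{1,p}>1$. Then $I_p(v_1\otimes u)\ne0$ for some $v_1\in\pi_{1,p}$ and some admissible $u$. If $B$ splits at $p$ and $\pi_{2,p}$ is not supercuspidal, one can take $u=\one_D\otimes w$, with $\one_D$ lifted as in Lemma~\ref{lem:AV}.
\end{proposition}

\begin{proof}
Suppose first that $B$ splits at $p$ and that one factor, say $\pi_{2,p}$, is not supercuspidal. It suffices to find lifts whose supports in $\A^1$ are at positive distance, for then $x_2-x_3$ is invertible on $W_2\hot W_3$.

Let $\pi_{3,p}$ be supercuspidal. The translates of the $\one_D$ span $\pi_{2,p}$, so by invariance $I_p$ is nonzero on some $v_1\otimes\one_D\otimes w$. Lift $w$ by Lemma~\ref{lem:DS}. The set $x(Z)$ is at positive distance from $\Q_p$, and we conclude by subdividing $D$.

Let $\pi_{3,p}$ be non-supercuspidal. The sections of $\mathcal I_2\otimes\mathcal I_3$ vanishing on the diagonal form a subrepresentation, generated by the $\one_D\otimes\one_{D'}$ with $D\cap D'=\emptyset$. If one factor is special, it maps onto $\pi_{2,p}\otimes\pi_{3,p}$, since we may subtract sections that are constant in that variable. If both are principal series, the quotient is $\Ind(\mu|\cdot|^{1/2},\mu'|\cdot|^{-1/2})$ with $\mu,\mu'$ unitary, and this has no tempered quotient. In both cases $I_p$ is nonzero on the subrepresentation.

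In the remaining cases Lemma~\ref{lem:DS} applies to both factors. Since $\G_p^1$ acts nontrivially on $\pi_{1,p}$, we have $I_p(v_1\otimes u)\ne0$ for some $u=(1-b)u'$ with $b\in\G_p^1$. Let $\gamma_0$ be the resulting functional on $\mathcal R=\cO(\cZ_2^\circ\times\cZ_3^\circ)$, where $A\in\mathcal R$ stands for $A\,dx_2\,dx_3$. Put $\delta=d/dx_2+d/dx_3$. We claim that there is a continuous functional $\gamma_1$ on $\mathcal R$ with
\begin{equation}\label{eq:gamma1}
\gamma_1\bigl((x_2-x_3)A+\delta F\bigr)=\gamma_0(A)\qquad(A,F\in\mathcal R).
\end{equation}

The divisor $\mathcal C=\cZ_2\times_{\PP^1}\cZ_3$ is a disjoint union of curves $\cM/U''$. Suppose $(x_2-x_3)A+\delta F=0$. Then $F$ is locally constant on $\mathcal C$, and $A\,dx_2\,dx_3=d\bigl(F\,d\log(x_2-x_3)\bigr)$ represents the restriction of the Gysin class of $F|_{\mathcal C}$ in $H^2_\dR(\cZ_2\times\cZ_3)$. This class is fixed by $b$, by (M2), so $\gamma_0(A)=0$. Thus \eqref{eq:gamma1} is well defined on $(x_2-x_3)\mathcal R+\delta\mathcal R$. This subspace is closed, being the preimage of the exact forms on the part of $\mathcal C$ above $\A^1$. The open mapping and Hahn--Banach theorems give $\gamma_1$.

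Now put $\gamma\bigl((x_2-x_3)^{-n-1}F\bigr)=\gamma_1\bigl((d/dx_2)^nF\bigr)/n!$. Since $\gamma_0$ kills derivatives, Leibniz's rule shows that $\gamma$ is well defined, extends $\gamma_0$, and kills the images of $d/dx_2$ and $\delta$. By continuity it extends to $W_2\otimes W_3$ and its localization once $Z_2$ and $Z_3$ are large.
\end{proof}

\subsection{The classes}

Let $s\ge1$, and fix $v_1\in\pi_{1,p}$ and an admissible $u$ together with its lifts and $\gamma$. The function $(\sv_2,\sv_3)\mapsto\sv_2^{r_2+s}\sv_3^{r_3+s}(\sv_2\wedge\sv_3)^{-s}$ is equivariant and homogeneous of bidegree $(r_2,r_3)$. Since $\gamma$ kills derivatives, the pairing
\begin{equation}\label{eq:beta}
\beta:W_2\otimes W_3\to\sL_{r_1}(-s),\qquad\beta(\mu\otimes\nu)=\gamma\Bigl(\frac{\sv_2^{r_2+s}\sv_3^{r_3+s}}{(x_2-x_3)^s}\,\mu\otimes\nu\Bigr)
\end{equation}
is equivariant. For $\phi_i\in\pi_i^p$ fixed by $U^p$, and $U_p$ small, we define the \emph{diagonal class}
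\[
\kappa_U(\phi_1,\phi_2,\phi_3)=\mathrm{tr}\bigl((\phi_1\otimes v_1)\cup\beta(\tilde\phi_2\cup\tilde\phi_3)\bigr)\in H^1(\Q,\mathbf V).
\]
Here we use the pairing $\sL_{r_1}\otimes\sL_{r_1}\to E(r_1)$ and the trace $H^3_c(Y_U,\mathbf V(1))\to H^1(\Q,\mathbf V)$.

For balanced weights we take $u=v_2\otimes v_3$ and $\tilde\phi_i=\phi_i\otimes v_i$, and let $\beta:\sL_{r_2}\otimes\sL_{r_3}\to\sL_{r_1}(-s)$ be the Clebsch--Gordan projection. The same formula then gives the usual diagonal class.

In both cases it is enough that one of the three classes has compact support. The trilinear map $\vol(U)\kappa_U$ is independent of $U$. It is $\G^p$-invariant up to a power of $|\Nrd|$, and the central characters show that this power is trivial in the unitary normalization.

\section{Theta series and ring class fields}\label{sec:theta}

Fix a model metric on $\omega$ at one level and pull it back to all smaller levels. A set of modular forms over $\C_p$, of fixed weight and arbitrary levels, is \emph{bounded} if its supremum norms are bounded. By the maximum principle, it suffices to check this on the quasi-compact locus of potentially good reduction. Elements of group rings are measured by their coefficients.

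\begin{lemma}\label{lem:split}
The Galois-equivariant splitting of \eqref{eq:HT} sends bounded sets of modular forms to bounded subsets of $\tilde H^1\otimes\sL_r\otimes\C_p$.
\end{lemma}

\begin{proof}
At the base level, $H^1(X_{\C_p},\sL_r\otimes\omega^{-r-2}\otimes\hat\cO)$ is an extension of $H^0(X,\cO)\otimes\C_p(-1)$ by $H^1(X,\omega^{-2r-2})\otimes\C_p(r)$. By Tate's theorem, $1$ has a unique Galois-equivariant lift $\zeta$. The splitting at any level is $\theta\mapsto\theta\cdot\zeta$. By quasi-compactness some $p^a\zeta$ is integral. So if $|\theta|\le1$, then $p^a\theta\zeta$ comes from the cohomology of $\sL_r^\circ\otimes\hat\cO^+$, for a fixed lattice $\sL_r^\circ$. By the primitive comparison theorem \cite{Sch13,DLLZ}, this is almost isomorphic to $H^1(\overline Y_U,\sL_r^\circ)\otimes\cO_{\C_p}$.
\end{proof}

Assume that $\theta_\psi$ transfers to $B$. Then no prime ramified in $B$ splits in $K$, so $K\subset B$. Thus $B$ is a hermitian plane over $K$, and a symplectic space of dimension four over $\Q$. The group
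\[
\mathbf R=\{(z,b)\in K^\times\times B^\times:\mathrm N z=\Nrd b\}
\]
acts on it by $y\mapsto z^{-1}yb$, through the unitary group. Let $\varpi$ be the Weil representation of $\mathbf R(\A)$, twisted by a Hecke character of $z$ so as to remove the splitting character, and let $\vartheta$ be the theta functional. At a split prime $q$, write $z=(z_1,z_2)$. Then $\varpi$ has the model
\begin{equation}\label{eq:weil}
\varpi(z,b)\Phi(y)=|z_2/z_1|^{1/2}\,\Phi(z_1^{-1}yb),\qquad\Phi\in\mathscr S(\Q_q^2),
\end{equation}
for either ordering of the two primes above $q$.

At infinity the Fock model is $\C[\mathsf X,\mathsf Y]$, where the norm one elements of $K$ act on $\mathsf X,\mathsf Y$ with weights $\pm1$. The vectors $\mathsf X^j$ and $\mathsf Y^j$ have lowest weight $j+1$ for $\mathrm{SL}_2(\mathbb R)$. So for $\Phi$ in a Schr\"odinger model $\mathscr S(\A_f^2)$, the theta series of $\mathsf X^j\otimes\Phi$ is a holomorphic form $\vartheta^j_\Phi$ of weight $j+1$ for a congruence subgroup of $B^1$. The same applies to $\mathsf Y^j$.

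Call a subset of $\mathscr S(\A_f^2)$ bounded if its members have uniformly bounded $p$-adic values and lie in $\mathscr F\otimes\mathscr S((\A_f^p)^2)$ for a fixed finite-dimensional $\mathscr F\subset\mathscr S(\Q_p^2)$. At $\ell\ne p$, the Weil operators and the changes of model involve only roots of unity and powers of $\sqrt\ell$. Hence the translates of a bounded set by a compact subset of the finite adelic metaplectic group form a bounded set.

\begin{lemma}\label{lem:bdd}
For fixed $j$ and $\Phi$ in a bounded set, the forms $\vartheta^j_\Phi$ are bounded.
\end{lemma}

\begin{proof}
For $\Phi,\Phi'$ in bounded sets, consider the Siegel theta series of genus two
\[
F(\tau)=\sum_{y,y'\in\Q^2}\Phi(y)\Phi'(y')\,(y+iy')^j\,e^{\pi i({}^ty\tau y+{}^ty'\tau y')}.
\]
It is a holomorphic form of weight $\Sym^j\otimes\det$, because $(1,i)$ is isotropic. After multiplication by a fixed constant, all its $\mathrm{Sp}_4(\Z)$-translates have Fourier coefficients in $\cO_{\C_p}$. Their elementary symmetric functions, taken in the symmetric algebra, are forms of level one with integral expansions. By the $q$-expansion principle \cite[Ch.~V]{FC}, these take integral values at every principally polarized abelian surface over $\cO_{\C_p}$. A polynomial ring over $\cO_{\C_p}$ is integrally closed, so $F$ also takes integral values there.

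Pull $F$ back to the Shimura curve, where $K$ splits the Hodge bundle into two lines, and project to the $j$-th power of the first. Up to a constant we obtain the theta series of $(\mathsf X+i\mathsf X')^j\otimes\Phi\otimes\Phi'$, namely
\[
\sum_{a=0}^j\binom ja i^{j-a}\,\vartheta^a_\Phi\,\vartheta^{j-a}_{\Phi'}.
\]
These forms are therefore bounded, and by induction on $j$ so are the $\vartheta^j_\Phi\vartheta^0_{\Phi'}$. Let $\vartheta^0_{\Phi'}$ run through the theta constants with half-integral characteristics. They have no common zero, so their maximum is bounded below on the locus of good reduction.
\end{proof}

Put $\cG_n=\Gal(K[n]/K)$. For a character $\chi$ of $\cG_n$, let $\pi_\chi$ be the representation attached to $M_\chi$, where $M_\chi^\vee=\Ind_K^\Q(\psi_{\mathfrak P}^{-1}\chi)(2-k)$. For $\chi=1$ we write $\pi_\psi$. We normalize the Artin map $z\mapsto[z]$ and a unitary Hecke character $\xi$ so that $\pi_\chi$ is the transfer of the automorphic induction of $\xi\chi$.

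For a prime $q\in\cS$ put
\[
\Phi_q^0=\one_{\Z_q^2},\qquad\Phi_q^1=(q-1)\one_{q^2\Z_q\times(1+q\Z_q)},
\]
and let $U_q$ consist of the $\mat abcd\in\GL_2(\Z_q)$ with $q^2\mid c$ and $a\equiv d\pmod q$. If $U$ is maximal at the primes in $\cS$, let $U(n)$ be obtained by putting $U_q$ at each $q\mid n$.

\begin{proposition}\label{prop:theta}
Let $\phi\in\pi_\psi^p$ be spherical at the primes in $\cS$, and let $v\in\pi_{\psi,p}$. There are a level $U$ and a bounded family of forms $\theta_n$, $n\in\cS$, of weight $k$ and level $U(n)$, with coefficients in $\C_p[\cG_n]$, such that the following hold for all characters $\chi$ of $\cG_n$.
\begin{enumerate}
\item[(a)] $\chi(\theta_n)\in\pi_\chi$, and the augmentation of $\theta_1$ is $\phi\otimes v$.
\item[(b)] If $nq\in\cS$, there is a $\GL_2(\Q_q)$-equivariant map $\mathscr S(\Q_q^2)\to\pi_\chi$ sending $\Phi_q^0$ to $\chi(\theta_n)$ and $\Phi^1_q$ to $\chi(\theta_{nq})$. Here $b$ acts by $\Phi\mapsto\mu(\det b)|\det b|^{1/2}\Phi(\,\cdot\,b)$, where $\mu$ is the component of $\xi\chi$ at a prescribed prime above $q$. The map factors through an irreducible principal series.
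\item[(c)] If $\chi$ is trivial at the places above $p$, then $\chi(\theta_n)\in\pi_\chi^p\otimes v$. If $p$ splits and $v=\one_D$, then $\chi(\theta_n)\in\pi_\chi^p\otimes\one_D$ for every $\chi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\G(\A)^+$ be the group of those $b$ for which $\Nrd b$ is the norm of an id\`ele $z_b$ of $K$. On this group put
\[
\theta(\xi\chi,\Phi)(b)=\int_{K^1\backslash\A_K^1}\vartheta\bigl(\varpi(z_by,b)\Phi\bigr)\,\xi\chi(z_by)\,dy,
\]
where $\Phi_\infty$ is whichever of $\mathsf X^{k-1},\mathsf Y^{k-1}$ matches $\xi_\infty$. Extend it to $\G(\Q)\G(\A)^+$ by left invariance, and by zero elsewhere. It is a holomorphic form of weight $k$.

At a split prime $q$, formula \eqref{eq:weil} shows that $\Phi_q\mapsto\theta(\xi\chi,\Phi)$ is equivariant for the action in (b), and that the centre acts on the image by a unitary character. The corresponding coinvariants of $\mathscr S(\Q_q^2)$ are the irreducible principal series induced from $(\xi\chi)_q$, since evaluation at $0$ has non-unitary central character. The split primes determine a Galois representation on $G_K$, so $\theta(\xi\chi,\Phi)\in\pi_\chi$.

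We have $\theta(\xi,\Phi)\neq0$ for some pure tensor $\Phi$. Indeed, by the Rallis inner product formula \cite{GQT}, whose $L$-value here is $L(1,\xi/\xi^\cc)\ne0$, it suffices that the local lifts be nonzero. Every character of $K_v^1$ lifts to the split plane, and every nontrivial one lifts to the anisotropic plane \cite{HKS}. At a prime ramified in $B$, the form $\theta_\psi$ is supercuspidal, so $\xi$ is nontrivial on $K_v^1$.

At a split prime we may replace $\Phi_q$ by any function with nonzero image in the principal series. So we take $\Phi_q=\Phi^0_q$ for $q\in\cS$. Let $\Phi_n$ be obtained by putting $\Phi_q^1$ at each $q\mid n$, and define $\theta_n$ by the integral above for $\Phi_n$, with $\xi(z)[z]$ in place of $\xi\chi(z)$. It is fixed by $U_q$, because $U_q$ is generated by $\Z_q^\times$ and by matrices which fix $\Phi_q^1$ and have determinant $1$ modulo $q$. This gives (b).

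The components on which $\theta_n$ is nonzero are represented by $(z_b,b)$ in a fixed compact subset of $\mathbf R(\A_f)$. The integral is a fixed finite sum of integrals over $\prod_{q\mid n}\Z_q^\times$. The integral of $\varpi(y,1)\Phi^1_q\,[y]$ over $\Z_q^\times$ has integral coefficients, since the factor $q-1$ cancels the volume of $1+q\Z_q$. Hence the $\theta_n$ are bounded, by Lemma~\ref{lem:bdd}.

Finally, apply a fixed Hecke operator at $p$ which maps $\pi_{\psi,p}$ onto the line of $v$ without killing $\theta(\xi,\Phi)$. If $p$ splits and $v=\one_D$, we instead order the primes above $p$ so that \eqref{eq:weil} gives the chosen induced model, and take a $\Phi_p$ with image $\one_D$. We can take it supported where the coordinate which is nonzero on the cone over $D$ is a unit, and then its image is $\one_D$ for every unramified twist. A fixed Hecke operator away from $p$ and $\cS$ now gives (a). These operations preserve boundedness.
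\end{proof}

\section{Proof of the tame norm relations}\label{sec:norm}

We now prove Theorem~\ref{thmA}. Choose any indefinite $B$ to which $\theta_\psi,g,h$ transfer, and vectors $\phi_\psi,\phi_g,\phi_h$ away from $p$ which are spherical at the primes in $\cS$. Choose $v_1$ and $u$ as in \S\ref{sec:classes}. If $l\ge k+m$, we number the forms so that $\pi_2=\pi_\psi$, and take $u=\one_D\otimes w$ as in Proposition~\ref{prop:adm}. We list the arguments of $\kappa_U$ in the order $\theta_\psi,g,h$.

Apply Proposition~\ref{prop:theta} to $\phi_\psi$ and the chosen vector of $\pi_{\psi,p}$. Let $\Theta_n$ be the image of $\theta_n$ under the splitting of Lemma~\ref{lem:split}. The restriction of $M_\chi$ to $G_K$ is a sum of two characters with different Hodge--Tate weights. So $\chi(\Theta_n)$ is the tensor product of $\chi(\theta_n)$ with a vector in one of the two summands, the same one for all $\chi$. After applying $\cc$ if necessary, the $\Theta_n$ are thus a bounded family of $G_K$-invariant elements of
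\[
\tilde H^1\otimes\sL_{k-2}\otimes\C_p[\cG_n](\psi_{\mathfrak P}^{-1})(2-k).
\]
If $l\ge k+m$, then $p$ splits, and the scalar $\alpha$ of $\pi_\chi$ is the value at $\chi$ of a unit of $\cO[\cG_n]$. The construction of Lemma~\ref{lem:AV} then turns the $\Theta_n$ into a bounded family of measures, by which we replace them.

At a good inert prime $\ell$, the operator $T_\ell$ kills $\Theta_n$, and $S_\ell$ acts by a scalar independent of $n$. So Lemma~\ref{lem:HS} lifts the $\Theta_n$ to the curves $Y_{U(n),K}$ with a fixed denominator. Put
\[
\phi_{g,n}=\prod_{q\mid n}q^{-1}\bigl(1-\mat1{1/q}01\bigr)\phi_g.
\]
This vector is fixed by $U(n)^p$, and the attached classes have bounded denominators. Taking the cup product with the class attached to $\phi_h$ and applying Shapiro's lemma, we obtain, after multiplication by a constant, classes $\kappa_n\in H^1(K[n],T)\otimes\cO_{\C_p}$.Let $nq\in\cS$, and let $\chi$ be a character of $\cG_n$. Up to a common factor,
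\[
\chi(\kappa_n)=\kappa_{U(n)}(\chi(\theta_n),\phi_{g,n},\phi_h),\qquad\chi(\kappa_{nq})=\kappa_{U(nq)}(\chi(\theta_{nq}),\phi_{g,nq},\phi_h).
\]
Fix the components away from $q$. By Proposition~\ref{prop:theta}(b) and Theorem~\ref{thm:HK}, the form $\vol(U)\kappa_U$ on $\mathscr S(\Q_q^2)\otimes\pi_{g,q}\otimes\pi_{h,q}$ is a fixed class times the Rankin--Selberg integral
\[
\mathfrak Z(\Phi,W,W')=\int_{N(\Q_q)\backslash\GL_2(\Q_q)}\Phi((0,1)b)\,W(b)W'(b)\,\mu(\det b)|\det b|^{1/2}\,db.
\]
Here the Whittaker models are taken for opposite unramified characters $\mathbf e^{\pm1}$, and $\GL_2(\Z_q)$ has volume one. On the normalized spherical vectors, $\mathfrak Z(\Phi^0_q,W,W')=L(\frac12,\pi_{g,q}\times\pi_{h,q}\otimes\mu)$.

For $\Phi_q^1$, the compact variable of the Iwasawa decomposition is restricted to the subgroup $\Gamma_0(q^2)$, of volume $(q-1)\vol(U_q)$, and the integral over the centre is $1$. The operator $1-\mat1{1/q}01$ multiplies $W\mat a001$ by $1-\mathbf e(a/q)$, so only $a\in\Z_q^\times$ contributes. Therefore
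\[
\mathfrak Z\bigl(\Phi_q^1,q^{-1}(1-\mat1{1/q}01)W,W'\bigr)=\frac{q-1}q\vol(U_q)\int_{\Z_q^\times}\bigl(1-\mathbf e(a/q)\bigr)\,d^\times a=\vol(U_q).
\]
It follows that $\chi(\kappa_{nq})=L(\frac12,\pi_{g,q}\times\pi_{h,q}\otimes\mu)^{-1}\chi(\kappa_n)$. By the Eichler--Shimura relation, the two choices of $\mu$ give the values at $\chi$ of $P_{\mathfrak q}(\Fr_{\mathfrak q}^{-1})$ and of $P_{\bar{\mathfrak q}}(\Fr_{\bar{\mathfrak q}}^{-1})$. We make the first choice.

The norm relations now hold modulo torsion. The torsion is a quotient of $H^0(K[n],V/T)$. This group has bounded order, since the Frobenius of a good inert prime fixes every $K[n]$ and has no eigenvalue $1$ on $V$. A further constant therefore makes the relations exact. Finally, apply an $\cO$-linear map $\cO_{\C_p}\to\cO$ which does not kill the scalar relating $\kappa$ to $\kappa_U(\phi_\psi,\phi_g,\phi_h)$. This proves Theorem~\ref{thmA}.\qed

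\part{Arithmetic applications}

\section{The reciprocity law}

Let $s\ge1$, let $u=\sum v_a\otimes w_a$ be admissible, and let $\phi_i\in\pi_i^p$. Since $r_1>0$, the cohomology of $\sL_{r_1}$ on $\overline Y_U$ is concentrated in degree one. Hence $\beta(\tilde\phi_2\cup\tilde\phi_3)$ gives a class in
\[
H^1\bigl(\Q,\Hom(M_2\otimes M_3,H^1(\overline Y_U,\sL_{r_1})(-s))\bigr).
\]
Its dual exponential at $p$ is a filtered map $e\mapsto\Psi(\phi_2,\phi_3;e)$ on $\D(M_2)\otimes\D(M_3)$. As $r_2+r_3+s<r_1$, its values are modular forms of weight $r_1+2$.

\begin{theorem}\label{thm:ERL}
There are linear maps $e\mapsto v_a^e\in\pi_{2,p}$ on $\D(M_2)$ and $e\mapsto w_a^e\in\pi_{3,p}$ on $\D(M_3)$, defined over $\C_p$, which send $\omega_{M_2}$ to $v_a$ and $\omega_{M_3}$ to $w_a$, such that for all $\phi_2,\phi_3$
\[
\Psi(\phi_2,\phi_3;e_2\otimes e_3)=\pm\frac{(r_1-s+1)!}{r_1!}\sum_a\bigl[\phi_2\otimes v_a^{e_2},\,\phi_3\otimes w_a^{e_3}\bigr].
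\]
\end{theorem}

\subsection{A local model}

Fix a $\overline\Q_p$-point of the tower at which $x=\infty$. Near it, over a finite extension $F$ of $E$, the connection $\sV_\dR$ has a horizontal basis $\eta_0,\eta_1$ such that $\eta_1\wedge\eta_0$ is the canonical basis of $\D(E(1))$ and $\omega$ is spanned by $\omega_0=\eta_0+\tau\eta_1$, for a local parameter $\tau$. We trivialize modular forms by powers of $\omega_0$. The Kodaira--Spencer map sends $\omega_0^2$ to $d\tau$. By its $\mathrm{SL}_2$-covariance, the bracket is given by \eqref{eq:RC} with derivatives in $\tau$.

Let $R$ be the affinoid algebra of a small disc around the point, on which $\mathsf q=\exp(\tau/p^j)$ is a coordinate. Adjoining $\overline F$ and the $p$-power roots of $\mathsf q$ gives an affinoid perfectoid cover with group $\Gamma=\Delta\rtimes G_F$, where $\Delta\cong\Z_p(1)$. Let $\BB$ be the value of $\BB_\dR^+$ on this cover and let $\mathsf B=B_\dR^+$. All computations are made modulo a sufficiently high power of Fontaine's element $t$.

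Embed $R$ in $\BB$ by $\mathsf q\mapsto[\mathsf q^\flat]$. Then, by \cite[\S6]{Sch13},
\begin{equation}\label{eq:dec}
\BB=\widehat{\bigoplus}_{b\in\Z[1/p]\cap[0,1)}(R\hot_F\mathsf B)\,[\mathsf q^\flat]^b,\qquad\sigma t=\epsilon(\sigma)t,\qquad\sigma\tau=\tau+\mathsf k(\sigma)t,
\end{equation}
where $\mathsf k:\Gamma\to p^j\Z_p$ is a cocycle. The class of $t\mathsf k$ corresponds to $d\tau$ in \eqref{eq:HT}, up to a fixed sign.

By the relative comparison theorem \cite[\S\S7--8]{Sch13}, the elements $t\eta_1$ and $\eta_0+\tau\eta_1$, with $\tau$ taken in $\BB$, form a basis of $\sV\otimes_E\BB$. In this basis $\sigma$ acts by $\mat{\epsilon(\sigma)}{\mathsf k(\sigma)}01$. Let $\mathsf P$ be the matrix expressing it in terms of the universal basis of $\sV$. Modulo $t$, this is a continuous function on the product of our cover with the tower, and it is upper triangular at our point.

Approximate that value by an upper triangular matrix over $F$, and change the basis of $F^2$ accordingly. This makes an affine substitution in $x$ and does not affect our constructions. After shrinking the level and the disc, and enlarging $F$ and $j$, both $\mathsf P\bmod t$ and the image of $\Gamma$ are as close to $1$ as we wish.

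The matrix $\mathsf P$ then acts on $W\hot_E\BB$ for any finitely many steps of our coefficient modules. Twisting by $\mathsf P$ identifies the cohomology of the sheaf $W\hot\BB$ on the disc with $H^*(\Gamma,W\hot\BB)$, where $\sigma$ acts on $W$ through $\mat{\epsilon(\sigma)}{\mathsf k(\sigma)}01$. The maps $\gamma_v(\sv^r\,\cdot\,)$ and $\beta$ keep their formulas, because they are equivariant. The twist $(-s)$ becomes a factor $t^{-s}$.

For $\mu\in W$, let $c_\mu(\sigma)$ be the unique solution of $\partial c_\mu(\sigma)=\sigma\mu-\mu$. Explicitly, if $\sigma$ acts as $\exp(\partial\circ(ax+b))$, then
\begin{equation}\label{eq:cmu}
c_\mu(\sigma)=(ax+b)\,\frac{\sigma-1}{\log\sigma}\,\mu.
\end{equation}
Since $\sigma\partial=\epsilon(\sigma)\partial\sigma$, the cochain $tc_\mu$ is a cocycle. For $G\in R$, the operator $G(\tau+tx)$ on $W\hot\BB$, defined by Taylor expansion, commutes with $\Gamma$.

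\begin{lemma}\label{lem:cocycle}
After passing to a later step, every class in $H^1(\Gamma,W\hot t^{-r}\BB)$ is represented by a finite sum $\sum t\,G_i(\tau+tx)\,c_{\mu_i}$. The element $\sum G_i\otimes\mu_i\in R\otimes W/\partial W$ depends only on the class.
\end{lemma}

\begin{proof}
Let $\sigma_0$ generate $\Delta$. We may assume that $\sigma_0-1$ has norm less than $|p|^{1/(p-1)}$ on the steps in question. Then $\sigma_0-1$ is invertible on the part $b\ne0$ of \eqref{eq:dec} tensored with $W$, as one sees modulo $t$.

On the part $b=0$, the automorphism $\mu\otimes G\mapsto G(\tau+tx)\mu$ reduces us to the trivial action of $\Gamma$ on $R$. Now $\sigma_0-1$ is $\partial$ times an automorphism. By the open mapping theorem, $\partial$ is a topological isomorphism of $W$ onto a subspace with a finite-dimensional complement. Thus $H^0(\Delta,-)=0$, and, in the limit over steps,
\[
H^1(\Delta,-)=(W/\partial W)\otimes R\hot t^{-r}\mathsf B(-1).
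\]
The group $\Gamma$ acts trivially on $W/\partial W$. By Tate's theorem the $G_F$-invariants are $(W/\partial W)\otimes R$. Since $c_\mu(\sigma_0)\equiv\mathsf k(\sigma_0)\mu$ modulo $\partial W$, the cocycle $tG(\tau+tx)c_\mu$ maps to $\mu\otimes G$. Inflation--restriction finishes the proof.
\end{proof}

Given a lift and $e\in\D(M)\subset M\otimes t^{-r}\mathsf B$, pair $e$ with $\tilde\phi\in H^1(Y_U,W\otimes M^\vee)$ and restrict to the disc. Lemma~\ref{lem:cocycle} defines germs
\[
G_{e,v}(\phi)=\sum_i\gamma_v(\mu_i)\,G_i.
\]
For $e=\omega_M$ the class has coefficients in $t\BB$. Apply the map $W\to\sL_r$ given by $\gamma_v$, reduce modulo $t^2$ and project to $\omega^r$. On $\Delta$ we obtain $t\mathsf k\cdot G_{e,v}(\phi)\,\omega_0^r$. This computes the last map of \eqref{eq:HT}, so with a suitable sign convention
\begin{equation}\label{eq:top}
G_{\omega_M,v}(\phi)=\phi\otimes v.
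\end{equation}

\subsection{The cup product}

\begin{lemma}\label{lem:cup}
As germs at the chosen point,
\[
\Psi(\phi_2,\phi_3;e_2\otimes e_3)=\pm\frac{(r_1-s+1)!}{r_1!}\sum_a\bigl[G_{e_2,v_a}(\phi_2),\,G_{e_3,w_a}(\phi_3)\bigr].
\]
\end{lemma}

\begin{proof}
View $\sL_{r_1}$ as the dual of the polynomials of degree $\le r_1$ in $z$, with $\sv^{r_1}$ being evaluation at $x$. Define $\rho(\mu\otimes G)=\mu(G(\tau-tz))$ modulo $t^{r_1+1}$ on the part $b=0$ of $\sL_{r_1}\otimes\BB$, and let $\rho$ be zero on the rest. This gives a $\Gamma$-equivariant map
\[
\rho:\sL_{r_1}\otimes t^{s-r_1}\BB\longrightarrow Q:=R\hot\bigl(t^{s-r_1}\mathsf B/t^{s+1}\mathsf B\bigr),
\]
with $\Delta$ acting trivially on $Q$. Pair $\beta(\tilde\phi_2\cup\tilde\phi_3)$ with $e_2\otimes e_3$ and apply $\rho$. We compute in two ways the image of the resulting class under
\[
H^2(\Gamma,Q)\to H^1(G_F,Q(-1))=R\cdot\log\epsilon.
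\]

The image in cohomology with $B_\dR^+$-coefficients of a local class in a de Rham representation is its dual exponential times $\log\epsilon$ \cite[Ch.~II, \S1]{K93}. Modulo $t$, the map $\rho$ is the projection to $\omega^{r_1}$ used in \eqref{eq:HT}. So the first computation gives $\pm\Psi\cdot\log\epsilon$.

For the second, by Lemma~\ref{lem:cocycle} it suffices to treat the cocycles $tG(\tau+tx_2)c_\mu$ and $tH(\tau+tx_3)c_\nu$. By polarization, for $n=i+j\le r_1$ the functional $\sv_2^{r_2+s}\sv_3^{r_3+s}$ sends $(x_2-z)^i(x_3-z)^j/i!\,j!$ to
\[
(-1)^j\frac{(r_1-n)!}{r_1!}\binom{r_3+s}i\binom{r_2+s}j(x_2-x_3)^n.
\]
Hence, by \eqref{eq:beta}, the cup product maps under $\rho$ to $\sum_nt^{n+2-s}C_nf_n$, where
\begin{align*}
C_n&=\frac{(r_1-n)!}{r_1!}\sum_{i+j=n}(-1)^j\binom{r_3+s}i\binom{r_2+s}jG^{(i)}H^{(j)},\\
f_n(\sigma,\sigma')&=\gamma\bigl((x_2-x_3)^{n-s}\,c_\mu(\sigma)\otimes\epsilon(\sigma)\sigma c_\nu(\sigma')\bigr).
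\end{align*}

Each $f_n$ is an analytic $2$-cocycle, with values in $F(n+2-s)$, of the image of $\Gamma$ in the affine group. For $n\ne s-1$ the group $H^2$ vanishes. For $n=s-1$ it is spanned by $\log\epsilon\cup\mathsf k$, and by Lazard's theorem the coefficient is the value of the associated Lie algebra cocycle on the pair $\mat1000,\mat0100$. By \eqref{eq:cmu}, the derivatives of $c_\mu$ in these directions are $x\mu$ and $\mu$. The coefficient is therefore
\[
\gamma\Bigl(\frac{x_2\mu\otimes\nu-\mu\otimes x_3\nu}{x_2-x_3}\Bigr)=\gamma(\mu\otimes\nu)=\sum_a\gamma_{v_a}(\mu)\gamma_{w_a}(\nu).
\]
Since $C_{s-1}=\frac{(r_1-s+1)!}{r_1!}[G,H]$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ERL}]
It remains to show that the germs $G_{e,v_a}(\phi_2)$ come from classical forms. Admissibility does not depend on $s$, so we may apply Lemma~\ref{lem:cup} with $s=1$ and $e_3=\omega_{M_3}$. By \eqref{eq:top}, the germs $G_a=G_{e,v_a}(\phi_2)$ solve the linear system
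\begin{equation}\label{eq:system}
\sum_aG_a\cdot(\phi_3\otimes w_a)=\pm\Psi_{s=1}(\phi_2,\phi_3;e\otimes\omega_{M_3})\qquad(\phi_3\in\pi_3^p).
\end{equation}
Its coefficients are algebraic sections on $\varprojlim_{U^p}Y_{U,\C_p}$.

The system has full rank in the $G_a$ at every point. Otherwise there would be $w\neq0$ such that all the forms $\phi_3\otimes w$ vanish at that point. They would then vanish on its $\G^p$-orbit, which is Zariski dense at each level. Moreover, every connected component contains a point with $x=\infty$, where the system is solvable in germs. So \eqref{eq:system} has a unique regular solution, and this solution is $\G^p$-equivariant in $\phi_2$.

In particular it is a Hecke eigenform. It has no poles at the cusps, since $T_\ell$ multiplies the largest order of a pole by $\ell$. By strong multiplicity one it lies in $\pi_2$, and by Schur's lemma $G_{e,v_a}(\phi_2)=\phi_2\otimes v_a^e$ for some $v_a^e\in\pi_{2,p}$. The same argument applies to $\pi_3$.
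\end{proof}

The Poincar\'e pairing on de Rham cohomology is invariant and perfect on cuspidal parts, and $\Fil^1$ is isotropic there. Pairing with $\phi_1\otimes v_1$ therefore gives
\begin{equation}\label{eq:ERL}
\vol(U)\exp^*(\kappa_U)(e_1\otimes e_2\otimes e_3)=\lambda_1(e_1)\,I^p(\phi_1\otimes\phi_2\otimes\phi_3)\sum_aI_p(v_1\otimes v_a^{e_2}\otimes w_a^{e_3}),
\end{equation}
where $\lambda_1$ is a nonzero functional on $\D(M_1)$ with kernel $\Fil^1$.

\begin{lemma}\label{lem:CM}
Suppose that $p$ splits in $K$, that $\pi_2=\pi_\chi$, and that $u=v\otimes w$ with $v=\one_D$. Let $\eta\in\D(M_\chi)$ span the summand, for the decomposition of $M_\chi|_{G_K}$, which does not contain $\omega_{M_\chi}$. Then $v^\eta=0$.
\end{lemma}

\begin{proof}
Let $\varepsilon_K$ be the quadratic character of $K$. Multiplication by the locally constant function $\varepsilon_K\circ\Nrd$ commutes with $\G_p$ and preserves $\pi_\chi\otimes M_\chi$. It acts there as $A\otimes A'$. Here $A$ is its action on modular forms, which involves only $\pi_\chi^p$, while $A'\omega_{M_\chi}=\omega_{M_\chi}$ and $A'\eta=-\eta$. It also commutes with the lift of Lemma~\ref{lem:AV}, by uniqueness. Being constant on each disc, it satisfies $G_{A'e,v}(A\phi)=A\,G_{e,v}(\phi)$. Hence $v^{A'e}=v^e$.
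\end{proof}

\section{Bounding the Selmer group}

\begin{proposition}\label{prop:Koly}
Let $\{\kappa_n\}$ satisfy the conclusions of Theorems~\ref{thmA} and~\ref{thmB}. Assume that each irreducible constituent of $V$ has determinant of infinite order on $G_{K(\mu_{p^\infty})}$. Let $V'$ be an absolutely irreducible summand of $V$ with $V'^{\cc}\cong V'^\vee(1)$. If the projection $\kappa'$ of $\kappa$ to $V'$ is not in $\Sel(K,V')$, then $\Sel(K,V')=0$.
\end{proposition}

\begin{proof}
Suppose not. Then there is a nonzero $\lambda\in\Sel(K,V'^\vee(1))$. After scaling, we represent $\kappa$ and $\lambda$ by cocycles with values in $T$ and $T^\vee(1)\cap V'^\vee(1)$.

Let $S$ be a finite $\cc$-stable set of primes of $K$ which contains those dividing $pN$ and generates the class group. By purity, all classes with values in $T$ or $T^\vee(1)$ over finite extensions of $K$ are unramified outside $S$. Let $L_0$ be generated over $K(\mu_{p^\infty})$ by the $p$-power roots of the $S$-units, and write $\bar\tau=\cc\tau\cc$. For $\tau\in G_K$ such that $\tau-1$ and $\bar\tau-1$ are invertible on $V$, put
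\[
\mathcal Q(\tau)=\bigl\langle(\tau-1)^{-1}\kappa(\tau),\lambda(\tau)\bigr\rangle+\bigl\langle(\bar\tau-1)^{-1}\kappa(\bar\tau),\lambda(\bar\tau)\bigr\rangle\in E(1).
\]
If $\tau\in G_{L_0}$, the eigenvalues of $\bar\tau$ on $V$ are the inverses of those of $\tau$.

\emph{Step 1: $\mathcal Q(\tau)\in\cO(1)$ for $\tau\in G_{L_0}$.} Let $a$ be large. By Chebotarev's theorem, choose a prime $q\in\cS$ with a Frobenius element $\varphi$ so close to $\tau$ that they act alike on $T/p^a$, $T^\cc/p^a$ and the $p^a$-th roots of the $S$-units, and that $\mathcal Q(\varphi)-\mathcal Q(\tau)\in\cO(1)$.

The quotient $\Z/p^a$ of $(\cO_K/q)^\times/(\Z/q)^\times$ kills the $S$-units. By class field theory it defines a cyclic extension $K'\subset K[q]$ of $K$, totally ramified above $q$ and completely split at $S$. Write $\cG=\Gal(K'/K)$ and $\ell:\cG\cong\Z/p^a$. The valuation of $P=P_{\mathfrak q}(1)$ is that of $\det(1-\tau\mid V)$, so we may assume $P^2\mid p^a$.

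Represent $\cor_{K[q]/K'}\kappa_q$ by a cocycle $z:G_K\to T[\cG]$ whose augmentation is exactly $P\kappa$. Extend $\ell$ linearly to $T[\cG]\to T/P$. Since the augmentation of $z$ vanishes modulo $P$, the cochain $b=\ell\circ z$ is a cocycle. We compute its local pairings with $\lambda$.

Outside $S$ and $q$ both classes are unramified. At $v\in S$, the class $b$ is the reduction of an integral combination of the localizations of $z$ at the places of $K'$ above $v$. For $v\nmid p$ these pair trivially with $\lambda$, which is locally torsion. For $v\mid p$, Theorem~\ref{thmB}(i) and the global reciprocity law give $\langle\kappa,\lambda\rangle_v=0$. By Theorem~\ref{thmB}(ii) the localizations again pair trivially with $\lambda$.

Let $v\mid q$. Take its Frobenius $\varphi_v\in\{\varphi,\bar\varphi\}$ in $G_{K'}$, after changing $\varphi$ by inertia. As $z$ is unramified over $K'$, locally it is the sum of the coboundary of some $y\in T[\cG]$ and an unramified cocycle with values in $T\cdot\sum_{\sigma\in\cG}\sigma$. Let $y_0$ be the augmentation of $y$. Then $b(\sigma)=\ell(\sigma)y_0$ on inertia, and $P\kappa(\varphi_v)\equiv(\varphi_v-1)y_0$ modulo $p^a$. Hence
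\[
y_0\equiv P(\varphi_v-1)^{-1}\kappa(\varphi_v)\pmod P.
\]
Up to a universal sign, the local pairing is $\langle y_0,\lambda(\varphi_v)\rangle$ times the ratio of $\ell$ to the tame character $I_v\to\mu_{p^a}$. Conjugation by $\cc$ inverts both characters, so this ratio is the same unit at the two places. The sum of the local pairings is zero. Thus $P\mathcal Q(\varphi)\equiv0\pmod P$, which proves Step~1.

\emph{Step 2: $\log\tau$ is invertible on $V$ for some $\tau\in G_{L_0}$ close to $1$.} The group $\Gal(L_0/K(\mu_{p^\infty}))$ embeds in a power of $\Z_p(1)$, so its $G_K$-coinvariants are finite. Hence the determinant of each constituent still has infinite order on $G_{L_0}$. This group is normal in $G_K$, so the Lie algebra of its image acts semisimply on $V$ and is reductive. Its centre $\mathfrak z$ has nonzero trace on each constituent. The subrepresentation $V^{\mathfrak z}$ is therefore zero, and a general element of $\mathfrak z$ is invertible.

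\emph{Step 3.} Let $L$ be the extension of $L_0$ cut out by $V\oplus V^\cc$, and let $\sigma\in G_L$. Apply Step~1 to the three terms of $\mathcal Q(\sigma\tau^{p^j})+\mathcal Q(\sigma^{-1}\tau^{p^j})-2\mathcal Q(\tau^{p^j})$, multiply by $p^j$, and let $j\to\infty$. We obtain
\begin{equation}\label{eq:quad}
\bigl\langle(\log\tau)^{-1}\kappa'(\sigma),\lambda(\sigma)\bigr\rangle+\bigl\langle(\log\bar\tau)^{-1}\kappa'(\bar\sigma),\lambda(\bar\sigma)\bigr\rangle=0.
\end{equation}

Restriction to $G_L$ is injective on $H^1(K,V')$ and $H^1(K,V'^\cc)$. Indeed, the image of $G_K$ on $V\oplus V^\cc\oplus E(1)$ has reductive Lie algebra, acting semisimply and without invariants on these modules, so its $H^1$ vanishes. The remaining subgroup of $\Gal(L/K)$ embeds in a power of $\Z_p(1)$, and by weights it has no nonzero equivariant map to $V'$ or $V'^\cc$.

The classes $\kappa'$ and $\lambda^\cc$ are independent in $H^1(K,V')$, because $\lambda^\cc$ is a nonzero Selmer class and $\kappa'$ is not a Selmer class. Their conjugates are independent in $H^1(K,V'^\cc)$. The determinants show that $V'\not\cong V'^\cc$. By Schur's lemma, the vectors $(\kappa'(\sigma),\lambda(\sigma),\kappa'(\bar\sigma),\lambda(\bar\sigma))$ therefore span $(V'\oplus V'^\vee(1))^2$ over $E$. They form an additive group, on which the nonzero quadratic form \eqref{eq:quad} vanishes. This is a contradiction.
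\end{proof}

\section{Proof of Theorems \ref{thmB} and \ref{thmC}}

\subsection{Proof of Theorem~\ref{thmB}}

By Theorem~\ref{thm:HK}, choose $B$ with $I\ne0$, and vectors away from $p$, spherical at the primes in $\cS$, on which $I^p$ does not vanish. We have $\dim\pi_{1,p}>1$. Indeed, if $k\ge l+m$ then $\pi_1=\pi_\psi$, and a CM form is never special; if $l\ge k+m$, then $B$ splits at $p$ by \eqref{P}. So we may choose $v_1$ and $u$ by Proposition~\ref{prop:adm}, and form the classes of \S\ref{sec:norm}. By \eqref{eq:ERL},
\begin{equation}\label{eq:nonzero}
\exp^*(\kappa)(e_1\otimes\omega_{M_2}\otimes\omega_{M_3})\neq0\qquad\text{for }e_1\notin\Fil^1.
\end{equation}

Let $\chi$ be a character of $\cG_n$ which is trivial above $p$. Then $M_\chi$ and $\pi_\chi$ are locally at $p$ the same as for $\chi=1$, and so $I_p$ is the same up to a scalar. By Proposition~\ref{prop:theta}(c), the $p$-component of $\chi(\theta_n)$ is also the same.

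If $k\ge l+m$, the vectors $v_a^e,w_a^e$ depend only on the lifts for $g$ and $h$. If $l\ge k+m$, the vectors $w^e$ depend only on the lift for $h$, and the $v^e$ are determined by Lemma~\ref{lem:CM}. In both cases \eqref{eq:ERL} shows that $\exp^*\chi(\kappa_n)$ lies on the line spanned by $\exp^*\kappa$.

If $p$ splits, this line is supported at one place above $p$. This is because its factor on $\D(M_\chi)$ kills $\omega_{M_\chi}$ in the first case and $\eta$ in the second. This proves (i). Summing over the characters of $\Gal(K'/K)$ proves (ii) with coefficients in $\C_p$. As (ii) is an $E$-linear condition, it survives the final projection to $\cO$ in \S\ref{sec:norm}.\qed

\subsection{Proof of Theorem~\ref{thmC}}

Assume $L(V,0)\ne0$, and take the classes just constructed. Since $k\ge2$, the character $\psi_{\mathfrak P}$ has infinite order on $G_{K(\mu_{p^\infty})}$. If $V$ is absolutely irreducible, its determinant on that group is $\psi_{\mathfrak P}^{-4}$ up to finite order, and Proposition~\ref{prop:Koly} applies with $V'=V$.

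Suppose instead that $V$ is reducible and that $g,h$ have no complex multiplication. By Goursat's lemma $h$ is a twist of $g$. Then $l=m$, so $k\ge l+m$, and $V=V'\oplus V''$, where $V'$ is an irreducible twist of $\Sym^2V_g$ and $V''$ is a character. Both are conjugate self-dual. On $G_{K(\mu_{p^\infty})}$ their determinants are $\psi_{\mathfrak P}^{-3}$ and $\psi_{\mathfrak P}^{-1}$, up to finite order.

The tensor $\omega_{M_2}\otimes\omega_{M_3}$ is symmetric. So \eqref{eq:nonzero} shows that $\kappa'\notin\Sel(K,V')$, and Proposition~\ref{prop:Koly} gives $\Sel(K,V')=0$. Finally, $L(V',s)$ is entire, so $L(V'',0)\ne0$. This is the central value of a twist of a CM newform, and $\Sel(K,V'')=0$ for every $p$ by Kato's theorem \cite[Thm.~14.2]{K04}.\qed

\end{document}
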